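\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\F{\mathbb{F}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\CPi{\mathbb{C}P^\infty}
\def\BP{\mathit{BP}}
\def\PP{\mathcal{P}}
\def\lra{\longrightarrow}
\def\leq{\leqslant}
\def\geq{\geqslant}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title[$\BP$ is not a Thom spectrum]
{The Brown--Peterson spectrum is not a Thom spectrum at odd primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Thom spectra over $BU$ and over $\Omega\Sigma\CPi$ split $p$-locally
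into suspensions of the Brown--Peterson spectrum $\BP$. Priddy showed that
$\BP$ is not itself the Thom spectrum of a double loop map. We prove that
at an odd prime $\BP$ is not the Thom spectrum of any spherical fibration,
with no multiplicative hypothesis. The same holds for all but finitely many
of Ravenel's spectra $T(n)$. At the prime $2$ we show that $\BP$ is not a
Thom spectrum over an $H$-space.
\end{abstract}

\maketitle

\section*{Introduction}

We begin with some background on Thom spectra. Fix a prime $p$. A map
$\zeta$ from a connected space $X$ to the classifying space
$B\GL_1(\mathbb{S}_{(p)})$ of stable $p$-local spherical fibrations has a
Thom spectrum $M\zeta$, and this is what we mean by a \emph{Thom spectrum
over $X$}. Examples are the localizations of the classical bordism spectra
and, by Mahowald~\cite{Ma1}, the Eilenberg--Mac~Lane spectrum $H\F_2$.

The Brown--Peterson spectrum~\cite{BP} has homology
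\[
H_*(\BP)=\Z_{(p)}[t_1,t_2,\ldots],\qquad |t_i|=2(p^i-1),
\]
and its mod~$p$ cohomology is free of rank one over $\PP^*$, the quotient
of the Steenrod algebra by the two-sided ideal generated by the Bockstein.
The spectrum $MU_{(p)}$ is a wedge of suspensions of $\BP$. Baker and
Richter~\cite[proposition~7.1]{BR} proved the same for the Thom spectrum
$M\xi$ over $\Omega\Sigma\CPi$, their model for the quasisymmetric
functions. Both base spaces also split $p$-locally~\cite[\S3]{BR}, and it
is natural to ask whether the summand $\BP$ is the Thom spectrum over some
smaller space.

The earlier results that we know of all need multiplicative structure.
Priddy showed that $\BP$ is not the Thom spectrum of a double loop map; his
argument appears in~\cite{Le} and is recounted in~\cite{De}.
Richter~\cite[theorem~7.2]{Ri} excluded higher loop maps by means of
Dyer--Lashof operations. For the connective $K$-theory spectra there are
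negative results of Mahowald~\cite{Ma2} and Rudyak~\cite{Ru}; see
also~\cite{AHL}.

We settle the question for odd $p$: \emph{the spectrum $\BP$ is not a Thom
spectrum over any space}. This is Theorem~\ref{thm:main}. In particular,
no choice of structure on stable normal bundles gives a bordism theory of
smooth manifolds whose localization at $p$ is $\BP$. For $p=2$ we exclude
all $H$-spaces, and hence all loop maps, but the general case remains open.

\bigskip

The first part of the paper applies to every prime. In
Section~\ref{sec:ideal} we show that a Thom structure on $\BP$ would give
an ideal of symmetric functions that is compatible with $K$-theory. In
Section~\ref{sec:H} we use $p$-adic analysis to prove that the rational
cohomology of the base would have many more generators than the homology
of $\BP$. This rules out $H$-spaces.

\medskip

In the second part $p$ is odd. We describe products in the cohomology of
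the base by symmetric polynomials in Section~\ref{sec:main}. In
Sections~\ref{sec:steinberg}--\ref{sec:rigid} we show that modulo $p$ these
polynomials are exactly the solutions of the relations defining the
Steinberg modules. In Section~\ref{sec:obstruction} we prove that this
structure has no lift modulo $p^2$, because a lift would make the
Teichm\"uller section $\F_p\lra\Z/p^2$ additive.

\part{Consequences of a Thom structure on $\BP$}

\section{From spherical fibrations to symmetric functions}
\label{sec:ideal}

We put $q=p-1$, write $\ord$ for the $p$-adic valuation, and set
$K(-)=K^0(-;\Z_p)$. For $p=2$ we read $\PP^j$ as $Sq^{2j}$. The component
of the Chern character in $H^{2n}$ is $\ch_n$.

Suppose that a space or a connective spectrum has $\Z_{(p)}$-homology which
is even, free and of finite type. Then $\ch$ is injective, and we use it to
identify $K$-theory with its image. An element $\theta$ has
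\emph{filtration $n$} if $\ch_i\theta=0$ for $i<n$. The \emph{leading terms}
$\ch_n\theta$ of such elements make up exactly $H^{2n}(-;\Z_p)$.
Adams~\cite{Ad1} proved that $p^j\ch_{n+jq}\theta$ is then integral, and that
\begin{equation}\label{eqn:adams}
p^j\ch_{n+jq}\theta\equiv\pm\chi(\PP^j)\ch_n\theta \pmod p
\end{equation}
with a universal sign. We denote cohomology Thom classes by $U$.

\begin{defn}\label{defn:ideal}
A homogeneous ideal $J$ of $H^*(BU;\Z_p)$ is a \emph{$\BP$-ideal} if
\begin{enumerate}
\item[(a)] the quotient by $J$ is torsion-free;
\item[(b)] the map $\PP^*\lra H^*(MU;\F_p)/JU$,
$\alpha\mapsto\alpha U$, is bijective;
\item[(c)] every homogeneous element of $J$ is the leading term of some
$\theta\in K(BU)$ all of whose components $\ch_n\theta$ lie in $J\otimes\Q$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:ideal}
If $\BP$ is a Thom spectrum over $X$, then $H^*(X;\Z_p)$ is the quotient of
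$H^*(BU;\Z_p)$ by a $\BP$-ideal.
\end{prop}

The proof uses the cannibalistic classes of Adams~\cite{Ad2}. At the prime
$2$ we need a preliminary observation.

\begin{lem}\label{lem:sq2}
If $p=2$ and $\BP$ is a Thom spectrum over $X$, then the homology of
$R=H^*(X;\F_2)$ with respect to $Sq^2$ vanishes in degrees above $2$.
\end{lem}
\begin{proof}
Write $Sq^{2i}U=w_iU$. The class $w_2$ spans $H^4$, and the Cartan formula
gives $0\neq Sq^4Sq^2U=(w_1w_2+w_1^3)U$. Thus $w_1^2\neq w_2$, and so
$w_1^2=0$. Now $(R/(w_1))U$ is a quotient of $\PP^*/\PP^*Sq^2$, and $(w_1)$
is a quotient of $\Sigma^2R/(w_1)$. Comparing Poincar\'e series shows that
both quotient maps are isomorphisms. They commute with $Sq^2$, and the
$Sq^2$-homology of $\PP^*/\PP^*Sq^2$, the double of $H^*(H\Z;\F_2)$, is
concentrated in degree zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ideal}]
As $\pi_0\BP=\Z_{(p)}$, the fibration is orientable, so $X$ has the
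$\Z_{(p)}$-homology of $\BP$. Let $\mathcal{T}$ be the group of those
$\tau\in1+\prod_{n>0}H^{2n}(X;\Q_p)$ for which $\psi^k\tau/\tau\in K(X)$
for all $k\in\Z_p^\times$. If $\tau U$ is the character of a $K$-theory
Thom class, then $\tau\in\mathcal{T}$. In particular $\mathcal{T}$ contains
$1+\widetilde K(X)$ and, for $V\in\widetilde K(X)$, the class
\[
\tau(V)=\exp\Bigl(\frac{c_1(V)}2+\sum_{n\geq2}\frac{B_n}n\ch_nV\Bigr),
\]
where the $B_n$ are the Bernoulli numbers. We claim that each
$\tau\in\mathcal{T}$ is a product $u\,\tau(V)$ with $u\in1+\widetilde K(X)$.
By successive approximation it suffices to realize the first non-constant
term $x\in H^{2n}$ of $\tau$ as the first non-constant term of such a
product, with $u-1$ and $V$ of filtration $n-1$.

If $p$ is odd, then $q$ divides $n$. For a topological generator $k$ of
$\Z_p^\times$ the class $(k^n-1)x$ is integral, and
$\ord(k^n-1)=-\ord(B_n/n)$ by von Staudt's theorem. So a class $\tau(V)$
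with $V$ of filtration $n$ will do.

Let $p=2$ and let $n$ be odd. Taking $k=-1$ shows that $y=2x$ is integral.
For $n=1$ we use $\tau(V)$ with $c_1(V)=y$. For $n\geq3$ the class
$\psi^{-1}\tau/\tau$ has no term in $H^{2n+2}$, so $Sq^2y=0$
by~\eqref{eqn:adams}. Lemma~\ref{lem:sq2} then provides $\theta$ of
filtration $n-1$ with $\ch_n\theta=x$. We take $u=1+\theta$ and cancel its
term in $H^{2n-2}$ by a class $\tau(V)$ with $V$ of filtration $n-1$.

Let $p=2$ and let $n$ be even. Taking $k=-1$ shows that twice the term of
$\tau$ in $H^{2n+2}$ is integral. Hence the term of $\psi^5\tau/\tau$ in
that degree is integral. As $\ord(5^n-1)=\ord(2n/B_n)$, the class
$y=2nx/B_n$ is integral and $Sq^2y=0$. Lemma~\ref{lem:sq2} provides $V$ of
filtration $n-1$ with $\ch_nV=y/2$. For $n=2$ we can take $c_1(V)=0$,
because $Sq^2$ vanishes on $H^2$. Then $\tau(V)$ realizes $x$, and the claim
follows.

Thus $\BP$ has a $K$-theory Thom class with character $\tau(V)U$.
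By~\eqref{eqn:adams} and the Cartan formula, the Chern classes of $V$ define
a $\PP^*$-linear map $H^*(MU;\F_p)\lra H^*(\BP;\F_p)$ preserving $U$. It is
onto, hence so is $H^*(BU;\Z_p)\lra H^*(X;\Z_p)$. The kernel $J$ satisfies
(a) and (b). Finally, $K(BU)\lra K(X)$ is onto on associated graded groups.
So elements of $J$ lift to its kernel, which gives~(c).
\end{proof}

\section{Thom spectra over $H$-spaces}\label{sec:H}

In this section we strengthen Priddy's theorem at all primes. The map to
$B\GL_1(\mathbb{S}_{(p)})$ is not required to be an $H$-map.

\begin{thm}\label{thm:H}
At no prime is $\BP$ a Thom spectrum over an $H$-space.
\end{thm}

Let $J$ be a $\BP$-ideal and put $A=(H^*(BU;\Z_p)/J)\otimes\Q$. This algebra
has the Poincar\'e series of $\BP$, and it is generated by the components
$\ch_m$ of the universal bundle. If $A$ were the cohomology of an $H$-space
it would be polynomial, and its generators would have degrees $2(p^i-1)$.
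The theorem therefore follows from the next result.

\begin{prop}\label{prop:generators}
For odd $p$, the class $\ch_m$ is indecomposable in $A$ for every positive
multiple $m$ of $q$. For $p=2$ it is indecomposable for all even $m>0$ or for
all odd $m>0$.
\end{prop}
\begin{proof}
Modulo decomposables, $\lambda^k=(-1)^{k-1}\psi^k/k$ on the universal bundle
of virtual dimension zero. If $\Delta$ is the forward difference operator in
a variable $a$, this gives
\begin{equation}\label{eqn:gamma}
\ch\gamma^k\equiv(-1)^{k-1}\sum_{m\geq1}(\Delta^{k-1}a^{m-1})(1)\,\ch_m
\quad\text{modulo decomposables}.
\end{equation}
By Mahler's theorem, each $\theta\in K(BU)=\Z_p[[\gamma^1,\gamma^2,\ldots]]$
thus determines a $\Z_p$-valued measure $\mu$ on $\Z_p$ such that the
coefficient of $\ch_m$ in $\ch\theta$ is $\int a^{m-1}d\mu$.

Let $m$ range over the multiples of $q$ if $p$ is odd, and over one parity
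class if $p=2$. Suppose that some $\ch_{m_0}$ in this range is decomposable
in $A$; necessarily $m_0\geq2$. Condition (c) gives a measure whose moment
$\int a^{m-1}d\mu$ is non-zero for $m=m_0$, but is zero whenever $\ch_m$ is
indecomposable. Put $\kappa=1+2p$. The usual power series of a measure on
$\Z_p^\times$ (see~\cite[chapter~12]{Wa}) give
\[
\int a^{m-1}d\mu=\sum_{j\geq0}p^{j(m-1)}\Phi_j(\kappa^m-1)
\qquad(m\geq2),
\]
where $\Phi_j\in\Z_p[[T]]$ is the contribution of $p^j\Z_p^\times$.

Let $\Phi$ be the first non-zero $\Phi_j$. If $\ch_m$ is indecomposable,
then $\ord\Phi(\kappa^m-1)\geq m-1$. By Weierstrass preparation there is
$c>0$ such that, for all large $m$ of this kind, $\kappa^m-1$ lies within
$p^{-cm}$ of one of the finitely many zeros of $\Phi$. If $m<m'$ belong to
the same zero, then $\ord(m'-m)\geq cm-2$. Hence there are only
$O(\log\log N)$ such $m$ below $N$.

If the proposition failed, the dimension of $A$ in degrees up to $2N$ would
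therefore be at most $N^{O(\log\log N)}$. But counting monomials in
$t_1,\ldots,t_r$ with $r=\lfloor\frac12\log_pN\rfloor$ shows that it is at
least $(\sqrt N/r)^r$.
\end{proof}

\part{Odd primes: Steinberg modules and an obstruction modulo $p^2$}

\section{The non-existence of a Thom structure}\label{sec:main}

From now on $p$ is odd. Here is our main result.

\begin{thm}\label{thm:main}
For odd $p$ there is no $\BP$-ideal. Consequently $\BP$ is not a Thom
spectrum.
\end{thm}

Recall that Ravenel's spectrum $T(n)$ maps to $\BP$ and has homology
$\Z_{(p)}[t_1,\ldots,t_n]$, see~\cite[\S6.5]{Ra}.

\begin{cor}
For each odd $p$, only finitely many of the $T(n)$ are Thom spectra.
\end{cor}
\begin{proof}
If $T(n)$ is a Thom spectrum, the proof of Proposition~\ref{prop:ideal}
gives an ideal $J^{(n)}$ that satisfies (a)--(c) in degrees below
$2(p^{n+1}-1)$. Grassmannians over $\Z_p$ are compact. So if there were
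infinitely many such $n$, a subsequence of the $J^{(n)}$ would converge in
each degree. The limit is an ideal satisfying (a) and (b), and it satisfies
(c) because $K(BU)$ is compact.
\end{proof}

The proof of Theorem~\ref{thm:main} occupies the rest of the paper. We assume
that $J$ is a $\BP$-ideal and we keep the notation $A$. By (a) and (b), $J$
contains the $c_i$ with $q\nmid i$. We may therefore replace $BU$ by its
Adams summand $W$, see~\cite[lecture~4]{Ad3}, for which
\[
H^*(W;\Z_p)=\Z_p[c_q,c_{2q},\ldots],\qquad
K(W)=\Z_p[[\gamma^q,\gamma^{2q},\ldots]].
\]
By Proposition~\ref{prop:generators}, neither the elements of $J$ nor their
lifts $\theta$ in (c) have linear terms in these generators.

We describe products in $A$ by polynomials, in the spirit of the use of
numerical polynomials in~\cite{BCRS}. Let
$\Lambda_r\subseteq\Q_p[a_1,\ldots,a_r]$ consist of the symmetric polynomials
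in which every exponent is congruent to $-1$ modulo $q$. A form of degree
$nq-r$ in $r$ variables is said to have \emph{level} $n$. Let $I$ be the
augmentation ideal of $A$ and let $C_r$ be the graded dual of $I^r/I^{r+1}$.
We embed $C_r$ in $\Lambda_r$ by
\[
f\longmapsto\sum\langle f,\ch_{m_1}\cdots\ch_{m_r}\rangle\,
a_1^{m_1-1}\cdots a_r^{m_r-1}.
\]
Level $n$ then corresponds to cohomological degree $2nq$. For $r\geq2$, the
\emph{slices} of a polynomial are its coefficients with respect to
$a_3,\ldots,a_r$. The slices of an element of $C_r$ lie in $C_2$.

We call a polynomial \emph{integral} if its coefficients lie in $\Z_p$, and
a bar denotes reduction mod~$p$. For a graded subspace $Y$ we write $\bar Y$
for the space of reductions of its integral elements. It has the same
Poincar\'e series as $Y$. We will determine the spaces $\bar C_r$ in
Proposition~\ref{prop:rigid}, and then obtain a contradiction from $C_2$ and
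$C_3$.

\section{Steinberg polynomials}\label{sec:steinberg}

Let $S_r\subseteq\bar\Lambda_r$ consist of the polynomials that satisfy
\begin{equation}\label{eqn:three}
f(u,v,\ldots)+f(v,w,\ldots)+f(w,u,\ldots)=0\qquad(u+v+w=0),
\end{equation}
where the remaining variables are fixed. For $r\leq1$ there is no condition.

Let $E_r$ be the space of linear forms in $\F_p[a_1,\ldots,a_r]$ and let
$N_r=\mathrm{St}\otimes\det^{-1}$ be the twisted Steinberg module of
$\GL(E_r)$ over $\F_p$. It is absolutely simple and projective. By Lee and
Szczarba~\cite{LS}, it is presented by generators
$\langle u_1,\ldots,u_r\rangle$, one for each basis, which are symmetric,
are homogeneous of degree $-1$ in each entry, and satisfy~\eqref{eqn:three}.
(Divide the modular symbols of~\cite[corollary~2]{KS} by their determinants.
The longer relations there follow from the three-term ones by induction.)
We identify $\langle u_1,\ldots,u_r\rangle$ with the rational function
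$1/(u_1\cdots u_r)$, which satisfies the same relations.

It follows that $S_r\cong\Hom_{\GL(E_r)}(N_r,\F_p[a_1,\ldots,a_r])$. Kuhn and
Mitchell~\cite{KM} computed this multiplicity; see also~\cite{WW}. Graded by
level, and with $d_i=(p^i-1)/q$, the Poincar\'e series of $S_r$ is
\begin{equation}\label{eqn:KM}
t^{d_r}\prod_{i=1}^r(1-t^{d_i})^{-1}.
\end{equation}
The sum over $r\geq0$ telescopes to $\prod_i(1-t^{d_i})^{-1}$. Hence in each
level $n$,
\begin{equation}\label{eqn:count}
\sum_r\dim C_{r,n}=\dim A^{2nq}=\sum_r\dim S_{r,n}.
\end{equation}

For $r=2$ we call the variables $a,b$ and put $L=a^pb-ab^p$. Modulo $p$ this
is, up to a scalar, the product of the $p+1$ linear forms, and it transforms
by the determinant. The polynomials
\[
f_{\beta,c}=L^{\beta q-1}(a^{cq}-b^{cq})\qquad(\beta,c\geq1)
\]
lie in $S_2$ and have level $\beta(p+1)+c-1$. In a given level they vanish to
different orders along $b=0$. By~\eqref{eqn:KM} they form a basis of $S_2$.

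Let $z\in\F_p[\GL(E_2)]$ be the central idempotent belonging to $N_2$. The
Steinberg module consists of the divisors of degree zero on the projective
line. From this one sees that the vectors of $N_2$ that transform like
$1/(ab)$ under monomial matrices are the multiples of $1/(ab)$. Therefore
$S_2=z\bar\Lambda_2$.

The projection $\varepsilon$ onto $\Lambda_2$ is given by an idempotent of
$\Z_p[\GL_2(\Z_p)]$, supported on the monomial matrices whose non-zero
entries are roots of unity. Choose a lift $Z$ of $z$ to this group ring and
define, in each degree,
\[
\pi=\lim_{k\to\infty}(\varepsilon Z\varepsilon)^{k!}.
\]
This is an idempotent operator on $\Q_p[a,b]$ with image in $\Lambda_2$. It
preserves $\Z_p[a,b]$, the polynomials with values in $\Z_p$ on $\Z_p^2$, and
the divided power algebra $\Gamma$ spanned by the $a^ib^j/(i!j!)$. On
$\F_p[a,b]$ and on $\Gamma/p$ it induces $z\varepsilon$.

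Let $s(i)$ be the sum of the $p$-adic digits of $i$, so that
$\ord(i!)=(i-s(i))/q$. The \emph{weight} of an exponent $i\equiv-1\bmod q$ is
the positive integer $(s(i)+1)/q$, and the weight of a monomial is the sum of
the weights of its exponents. If $a^ib^j$ has level $n$ and weight $w$, and
its exponents have weights $w_1,w_2$, then
\begin{equation}\label{eqn:weight}
\ord(i!j!)=n-w,\qquad n\geq p^{w_1-1}+p^{w_2-1}.
\end{equation}

\begin{lem}\label{lem:weight}
In levels at most $p^2$, the elements of $S_2$ involve only monomials of
weight at most $3$. The idempotent $z$ kills all monomials of weight $2$.
\end{lem}
\begin{proof}
In these levels $\beta<p$, so $s(\beta q-1)=p-2$. Each exponent of $b$ in
$L^{\beta q-1}a^{cq}$ modulo $p$ is thus a sum of $p-2$ powers of $p$, and
has weight $1$. The exponent of $a$ has weight at most $2$
by~\eqref{eqn:weight}. Symmetry gives the first statement.

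A monomial of weight $2$ lies in a quotient of $E_2^{\otimes(2p-4)}$. The
composition factors of this module occur in the modules
$L^i\cdot\mathrm{Sym}^{2p-4-2i}E_2$ with $i\leq p-2$. These lie in degrees
below $p^2-3$, where $N_2$ does not occur by~\eqref{eqn:KM}.
\end{proof}

\section{The quadratic relations}\label{sec:quadratic}

For $f\in\Q_p[a,b]$ let $\nu(f)$ be the minimum of $\ord f$ on $\Z_p^2$. We
know that $\nu(\pi f)\geq\nu(f)$. The following result is where we use that
the cohomology of $\BP$ is cyclic. The link between Steinberg modules and
Steenrod operations on $1/(x_1\cdots x_r)$ is due to Mitchell and
Priddy~\cite{MP}.

\begin{prop}\label{prop:isometry}
For every $f\in C_2$, homogeneous or not, $\nu(\pi f)=\nu(f)$. In particular
$\dim C_{2,n}\leq\dim S_{2,n}$.
\end{prop}
\begin{proof}
Write $k,l$ for positive multiples of $q$. Under the pairing of $\Lambda_2$
with quadratic expressions, $c_kc_l$ picks out the coefficient of
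$a^{k-1}b^{l-1}/((k-1)!(l-1)!)$. By~\eqref{eqn:gamma},
\begin{equation}\label{eqn:pairing}
\langle f,\gamma^k\gamma^l\rangle=(\Delta_a^{k-1}\Delta_b^{l-1}f)(1,1).
\end{equation}

First let $y\in H^*(W;\F_p)$ be a decomposable class with $yU=\alpha U$ for
some $\alpha\in\PP^*$. We claim that its quadratic part annihilates the
kernel of $z$ on $\varepsilon\Gamma/p$. Consider the Bott map from
$Y=S^2\wedge\CPi_+$ to $BU$, followed by the projection to $W$. If $\sigma$
and $x$ generate $H^2$ of the two factors, then $c_k$ pulls back to
$-\sigma x^{k-1}$ and
\[
\sum_j\PP^jU=\Bigl(1-\frac{\sigma x^{q-1}}{1+x^q}\Bigr)U.
\]
So $U\mapsto x^{-1}$, $\sigma x^iU\mapsto x^i$ is a $\PP^*$-linear embedding
of the Thom module in $\F_p[x^{\pm1}]$. For the sum of two such bundles on
$Y\times Y$, the class $yU$ becomes the symmetrization $h(x,x')$ of the
quadratic part of $y$, and $h=\alpha(1/(xx'))$. Steenrod operations commute
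with linear substitutions, also after inverting the linear forms. Hence $h$
lies in a quotient of the twisted Steinberg module generated by $1/(xx')$.
That module is dual to $N_2$, and $\F_p[x,x']$ is dual to $\Gamma/p$. This
proves the claim.

Now suppose that $\nu(f)=0<\nu(\pi f)$. Let $d$ be the largest value of $i+j$
for which $(\Delta_a^i\Delta_b^jf)(1,1)$ is a unit. As a function, $f$ is
congruent mod~$p$ to a polynomial in $\Lambda_2$ of degree $d$. Its top form
gives a non-zero element $g\in\varepsilon\Gamma/p$, and $zg=0$. Choose
$c_kc_l$ with $k+l=d+2$ that pairs non-trivially with $g$.

By (b) there is a class $y$ with $yU=\alpha U$ such that $c_kc_l-y$ is the
reduction of an element of $J$. In particular $y$ is decomposable. Lift that
element to $\theta$ as in (c). Since $\theta$ has no linear term, its
quadratic part pairs to zero with $f$. But by~\eqref{eqn:pairing} and the
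claim, this pairing is congruent mod~$p$ to
$\langle g,c_kc_l-y\rangle\neq0$.
\end{proof}

\section{Rigidity modulo $p$}\label{sec:rigid}

The aim of this section is the following result.

\begin{prop}\label{prop:rigid}
For every $r$ we have $\bar C_r=S_r$.
\end{prop}

The proof compares the values of a polynomial with its coefficients. A
monomial of degree $m$ is the top term of a polynomial whose values have
valuation about $m/q$. For an integral polynomial whose reduction is a
non-zero form of degree $m$, the best possible is $pm/(p^2-1)$, which is
smaller.

\subsection{An auxiliary result on values of polynomials}

We write $(a)_i=a(a-1)\cdots(a-i+1)$.

\begin{lem}\label{lem:values}
\emph{(i)} If $G$ is integral and $\bar G(1,b)$ vanishes to exact order $k$
at $b=0$, then $\nu(G)\leq k+\ord(k!)$.

\emph{(ii)} Let $T$ be a linear map from the integral polynomials of degree
at most $m$ to $\Z_p[a,b]$, with $\nu(Tf)\geq\nu(f)+e$. Suppose that $\bar T$
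vanishes in degrees below $m$, that $i+j=m$, and that $\bar T(a^ib^j)$ is a
non-zero form. If $L^k$ is the highest power of $L$ dividing this form, then
\[
\ord(i!j!)+e\leq k+\ord(k!).
\]
\end{lem}
\begin{proof}
On $p\Z_p$, the function $G(1,b)$ is a unit times a monic polynomial of
degree $k$. The $k$th difference of that polynomial with step $p$ is $p^kk!$.
This gives (i). For (ii), the polynomial $G=T((a)_i(b)_j)$ reduces to
$\bar T(a^ib^j)$ and has $\nu(G)\geq\ord(i!j!)+e$. Some linear form divides
$\bar G$ exactly $k$ times, so (i) applies after a change of coordinates in
$\GL_2(\Z_p)$.
\end{proof}

\subsection{The deviation from the Steinberg relations}

Assume that $\dim C_{2,n}=\dim S_{2,n}$ for all $n\leq D$. By
Proposition~\ref{prop:isometry}, $\pi$ maps $C_2$ isomorphically onto the
image of $\pi$ in these levels. For $f$ of degree at most $Dq-2$ we can
therefore define $\delta f\in\Lambda_2$ by
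\[
\pi f+\delta f\in C_2,\qquad\pi\delta f=0.
\]
The operator $\delta$ preserves degrees, $\delta=\delta\pi$, and
$\nu(\delta f)\geq\nu(f)$.

\begin{lem}\label{lem:lowest}
The operator $\delta$ preserves integral polynomials. If $\bar\delta\neq0$,
then the lowest level in which it is non-zero is $p+d+2$ for some $d$ with
$2\leq d\leq p-2$, and in that level $\bar\delta$ takes a value in which
$b^{2p-3}$ occurs.
\end{lem}
\begin{proof}
Let $e\geq0$ be minimal such that $T=p^e\delta$ preserves integral
polynomials. If $\bar T=0$, then $e=0$ and we are done. Otherwise let $n$ be
the lowest level in which $\bar T\neq0$. As $\bar T=\bar Tz\varepsilon$, it
is non-zero on $S_{2,n}$, so $n\geq p+1$. Choose a monomial that occurs in
$S_{2,n}$ and has non-zero image $F$, and let $w$ be its weight. By
Lemma~\ref{lem:weight} and~\eqref{eqn:weight},
\begin{equation}\label{eqn:lower}
n>p^2\ \ (w\geq4),\qquad n\geq p^2+p\ \ (w=5),\qquad n\geq2p^{w/2-1}.
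\end{equation}

We have $F\in\bar\Lambda_2$ and $zF=0$. Write
\[
F=L^k(ab)^jH(a^q,b^q),
\]
with $k$ maximal, $0\leq j\leq p-2$, and $H$ a form of degree $t$.
Interchanging the variables multiplies $H$ by $(-1)^k$. There are positive
integers $\beta,\sigma$ with $k+j=\beta q-1$ and $s(k)+j=\sigma q-1$. Then
\[
\ord(k!)=\beta-\sigma,\qquad n=k+2\beta+t=\beta(p+1)-1-j+t.
\]
Lemma~\ref{lem:values} says that $n-w+e\leq k+\beta-\sigma$, that is,
\[
\beta+\sigma+t\leq w-e.
\]

Suppose that $\sigma+t\geq2$. Then $n\leq(w-2)(p+1)$, with equality only if
$\sigma=t=1$, $j=0$ and $\beta=w-2$. If $w\leq3$, we must have $w=3$ and
equality. Then $F$ is a multiple of $f_{1,1}$, contrary to $zF=0$. If
$w\geq4$, then~\eqref{eqn:lower} leaves only $p=3$, $w=5$ and equality. But
then $k=5$, for which $\sigma=2$.

Hence $\sigma=1$ and $t=0$. So $k$ is even, $j$ is odd and $s(k)=p-2-j$. For
$p=3$ this gives $k=0$ and $n=2$, which is impossible. For $p\geq5$ the bound
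$n\leq(w-1)(p+1)-2$ and~\eqref{eqn:lower} show that $w\leq3$. Since
$n\geq p+1$, we conclude that $\beta=2$, $w=3$ and $e=0$. Now $k+j=2p-3$, so
$b^{2p-3}$ occurs in $F$. Also $s(k)<k$, so $k\geq p$ and $1\leq j\leq p-3$.
We put $d=p-1-j$.
\end{proof}

\begin{lem}\label{lem:vanishing}
If $D\geq p^2$, then $\bar\delta=0$.
\end{lem}
\begin{proof}
Suppose not, and take $d$ as in Lemma~\ref{lem:lowest}. Let $\ell_k(f)$ be
the coefficient of $b^k$ in $(\bar\delta f)(1,b)$. By
Lemma~\ref{lem:values}(i), $\ell_k(f)=0$ if $f$ has an integral lift, in the
domain of $\delta$, with $\nu>k+\ord(k!)$. Note that $\nu(L)\geq1$ and
$\nu(a^p-a)\geq1$, and that $(a^p-a)^p$ has the lift
\begin{equation}\label{eqn:lift}
\omega_2(a)=(a^p-a)^p-p^q(a^p-a),\qquad\nu(\omega_2)\geq p+1.
\end{equation}

The polynomials $f_{\beta,c}$ with $\beta\geq2$, and the differences
$f_{1,c+1}-f_{1,c}$, have lifts with $\nu\geq p-1$. Since
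$\bar\delta f_{1,1}=0$, it follows that $\ell_{p-2}=0$ identically. For
$c\geq2$ the difference
\[
f_{1,c+p}-f_{1,c}=L^{p-2}\bigl(a^{cq-p}(a^p-a)^p-b^{cq-p}(b^p-b)^p\bigr)
\]
has a lift with $\nu\geq2p-1$, so $\ell_{2p-3}$ vanishes on it. In level
$p+d+2$ the space $S_2$ is spanned by $f_{1,d+2}$. Thus
$\ell_{2p-3}(f_{1,c})\neq0$ for $c=d+2+(d-1)p$. This element has level
$n=d(p+1)+2\leq p^2$. So $\ell_{2p-3}$ is non-zero on a monomial $a^kb^l$ of
level $n$ and weight at most $3$.

The polynomial $G=\delta((a)_k(b)_l)$ is integral and has $\nu(G)\geq n-3$.
Put
\[
i=d(p^2-1)-1=(d-1)p^2+(p-1)p+(p-1-d),
\]
and let $g$ be the coefficient of $(a)_i(b)_{p-2}$ when $G$ is expanded in
falling factorials. The monomial $a^ib^{p-2}$ has level $n-1$ and weight $3$,
so $\ord(i!(p-2)!)=n-4$. As $g\,i!(p-2)!$ is a finite difference of $G$, we
get $g\equiv0\bmod p$.

On the other hand, $G$ lies in $\Lambda_2$ and has level at most $n$. Only
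its monomials $a^ib^{p-2}$, $a^{i+q}b^{p-2}$ and $a^ib^{2p-3}$ contribute to
$g$. The first two have coefficient zero mod~$p$ because $\ell_{p-2}=0$. The
third contributes $\ell_{2p-3}(a^kb^l)$ times the Stirling number
$S(2p-3,p-2)$. That number is the coefficient of $x^q$ in
\[
\prod_{r=1}^{p-2}(1-rx)^{-1}\equiv\frac{1+x}{1-x^q}\pmod p,
\]
so it is congruent to $1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
We first show by induction on $n$ that $\dim C_{r,n}=\dim S_{r,n}$ for all
$r$. By~\eqref{eqn:count} it suffices to prove
$\dim C_{r,n}\leq\dim S_{r,n}$, which we know for $r\leq2$. Take $D=n-1$ and
let $f\in\bar C_{r,n}$ with $r\geq3$. The slices of $f$ have level at most
$D$, so they are of the form $g+\bar\delta g$ with $g\in S_2$. If $n>p^2$,
then Lemma~\ref{lem:vanishing} gives $f\in S_r$.

If $n\leq p^2$, we show that $f=0$. The top form of a polynomial with
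$\nu\geq0$ lies in $\Gamma$, so $\delta(a^ib^j)\in i!j!\,\Gamma$.
By~\eqref{eqn:weight}, $\bar\delta$ does not raise weights. By
Lemma~\ref{lem:weight}, the slices of $f$ therefore involve only weights at
most $3$. Hence in each monomial of $f$ at most one exponent has weight
above $1$. If $f\neq0$, choose a monomial of maximal weight in $f$. By
symmetry we may assume that its first two exponents have weight $1$. By
maximality, the slice containing it involves only monomials of weight $2$.
This non-zero slice is killed by $z$, whereas $z(g+\bar\delta g)=g$.

This completes the induction. So $\delta$ is defined in all degrees and
$\bar\delta=0$. Thus $\bar C_r\subseteq S_r$, and the dimensions agree.
\end{proof}

\section{The obstruction modulo $p^2$}\label{sec:obstruction}

Put $(Rf)(a,b)=f(a,b)+f(b,c)+f(c,a)$, where $c=-a-b$. By the previous
section, the operator $\tilde\rho=p^{-1}R(\pi+\delta)$ preserves integral
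polynomials. It preserves degrees and satisfies
$\nu(\tilde\rho f)\geq\nu(f)-1$. Let $\rho$ be its reduction. For integral
$f\in C_2$ we have
\begin{equation}\label{eqn:rho}
Rf\equiv p\,\rho(\bar f)\pmod{p^2}.
\end{equation}
We will attach a symbol to $\rho$. The space $C_3$ forces this symbol to
vanish, while the space $C_2$ forces it not to.

\subsection{Operators of finite order}

Let $x=(a_1,\ldots,a_r)$. We say that a linear map $T\colon\F_p[x]\lra\F_p(x)$
has \emph{finite order} if it is a finite sum
\[
(Tf)(x)=\sum_{g,\mathbf{i}}c_{g,\mathbf{i}}(x)\,
(\partial^{(\mathbf{i})}f)(gx),
\]
where $g$ runs over all $r\times r$ matrices over $\F_p$, the
$\partial^{(\mathbf{i})}$ are divided derivatives, and the coefficients are
rational functions. The points $gx$ are distinct, so the coefficients are
unique. The terms with $g$ invertible and $|\mathbf{i}|=1$ can be written as
$\sum X_g\circ g$, with $g\in\GL(E_r)$ acting by substitution and $X_g$ a
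derivation of $\F_p(x)$. We define the \emph{symbol} of $T$ to be
\[
\sum_gX_g\otimes g\Bigl(\frac1{a_1\cdots a_r}\Bigr)
\in\mathrm{Der}(\F_p(x))\otimes_{\F_p}N_r.
\]
Poles and residues of a symbol always refer to the second factor. The symbol
of $h\circ T$, for $h\in\GL(E_r)$, is obtained by letting $h$ act on both
factors.

\begin{lem}\label{lem:symbol}
An operator of finite order that vanishes on $S_r$ has symbol zero.
\end{lem}
\begin{proof}
Embed $N_r$ as a left ideal in $\F_p[\GL(E_r)]$, and let $y$ be the image of
$1/(a_1\cdots a_r)$. Then $y$ maps all polynomials into $S_r$, so
$T\circ y=0$. Uniqueness of coefficients gives $\sum X_g\otimes gy=0$.
\end{proof}

\begin{lem}\label{lem:finite}
The operator $\rho$ has finite order.
\end{lem}
\begin{proof}
Let $\Theta(a,b,y)$ be the determinant with rows $(u,u^p-u,\omega_2(u))$ for
$u=a,b,y$, where $\omega_2$ is as in~\eqref{eqn:lift}. Its values on $\Z_p^3$
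are divisible by $p^{p+2}$. Its reduction is the Moore determinant
$\pm L\prod_{u\in E_2}(y-u)$, a form of degree $p^2+p+1$. Write
$\Theta^N=\sum_i\theta_i(a,b)y^i$ and put
$Tf=\sum_i\theta_i\,\tilde\rho(a^if)$. Evaluating at one point at a time
shows that $\nu(Tf)\geq\nu(f)+N(p+2)-1$.

If $\bar T\neq0$, then Lemma~\ref{lem:values}(ii) and the bound
$k+\ord(k!)\leq pk/q$ give $i,j$ with
\[
\ord(i!j!)+N(p+2)-1\leq\frac p{p^2-1}\bigl(i+j+N(p^2+p+1)\bigr).
\]
Now $\ord(i!j!)-p(i+j)/(p^2-1)$ is bounded below, and
\[
p+2-\frac{p(p^2+p+1)}{p^2-1}=\frac{p^2-2p-2}{p^2-1}>0.
\]
Hence $\bar T=0$ for large $N$. The same applies with $b^if$ in place of
$a^if$.

Rename the variables of the source of $\rho$ as $y,y'$, and extend $\rho$ to
an $\F_p(a,b)$-linear functional on $\F_p(a,b)[y,y']$. We have shown that it
kills the ideal generated by $\prod_u(y-u)^N$ and $\prod_u(y'-u)^N$. So it is
a finite combination of divided derivatives at the points of
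$E_2\times E_2$.
\end{proof}

\subsection{The cubic relations}

Let $\Xi$ be the symbol of $\rho$. Its derivations preserve degrees because
$\rho$ does.

\begin{prop}\label{prop:zero}
The symbol $\Xi$ is zero.
\end{prop}
\begin{proof}
Take variables $x_1,\ldots,x_4$, put $x_{ij}=x_i-x_j$, and identify $E_3$
with the span of the $x_{ij}$. The values of $\rho$ are invariant under
permutations of $a,b,c$ and under a common change of sign. So substituting
$(a,b)=(x_{ij},x_{jk})$ in $\Xi$ gives an expression $\Xi_{ijk}$ that does not
depend on the order of $i,j,k$.

For commuting variables $y_{ij}=-y_{ji}$ put
$R_{ijk}=y_{ij}y_{jk}+y_{jk}y_{ki}+y_{ki}y_{ij}$. Expanding shows that
\[
(y_{24}-y_{14})R_{123}+(y_{13}-y_{23})R_{124}
+(y_{23}-y_{24})R_{134}+(y_{14}-y_{13})R_{234}=0.
\]
An integral $F\in C_3$ is symmetric, and odd in each variable. We may thus
replace each monomial $y_{ij}y_{kl}y_{mn}$ in this identity by
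$F(x_{ij},x_{kl},x_{mn})$. Apply~\eqref{eqn:rho} to the slices of $F$ and
divide by $p$. The result is an operator of finite order that vanishes on
$\bar C_3=S_3$. Lemma~\ref{lem:symbol} gives
\begin{equation}\label{eqn:syzygy}
\frac{\Xi_{123}^{24}}{x_{24}}-\frac{\Xi_{123}^{14}}{x_{14}}
+\frac{\Xi_{124}^{13}}{x_{13}}-\frac{\Xi_{124}^{23}}{x_{23}}
+\frac{\Xi_{134}^{23}}{x_{23}}-\frac{\Xi_{134}^{24}}{x_{24}}
+\frac{\Xi_{234}^{14}}{x_{14}}-\frac{\Xi_{234}^{13}}{x_{13}}=0.
\end{equation}
Here a superscript $ij$ means that derivations are extended so as to kill
$x_{ij}$, and the division takes place in the second factor.

Let $\ell$ be a non-zero form in the span of $x_{12},x_{23}$ that is not
proportional to any $x_{ij}$. Only the first two terms can have a pole along
$\ell$, and $x_{14},x_{24}$ are independent modulo $\ell$. So $\Xi_{123}$ has
no such pole. Write the polar part of $\Xi_{ijk}$ along $x_{ij}$ as
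$X_{ij,k}\otimes1/(x_{ij}x_{jk})$. Then $X_{ji,k}=-X_{ij,k}$, and the residue
theorem gives
\begin{equation}\label{eqn:residues}
X_{12,3}+X_{23,1}+X_{31,2}=0.
\end{equation}
Put $\partial_i=\partial/\partial x_i$; the sum of these vanishes on
functions of the differences. We can write
$X_{12,3}=\alpha_{123}\partial_1-\alpha_{213}\partial_2$, where
$\alpha_{ijk}=\alpha(x_i,x_j,x_k)$ is a rational function of the differences,
homogeneous of degree one.

The residue of~\eqref{eqn:syzygy} along $x_{12}$ gives
$X_{12,3}^{24}-X_{12,3}^{14}=X_{12,4}^{23}-X_{12,4}^{13}$, that is,
\[
(\alpha_{123}+\alpha_{213})\partial_4=(\alpha_{124}+\alpha_{214})\partial_3.
\]
Hence $\alpha_{213}=-\alpha_{123}$ and $X_{12,3}=-\alpha_{123}\partial_3$.
By~\eqref{eqn:residues}, $\alpha$ is also invariant under cyclic
permutations, so it is alternating. Taking the residue of~\eqref{eqn:syzygy}
along $x_{13}$ and then along $x_{12}$ gives
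\[
X_{13,2}^{24}-X_{13,2}^{14}+X_{12,4}^{13}-X_{13,4}^{23}-X_{32,4}^{13}=0,
\]
that is,
\[
\alpha_{123}-\alpha_{124}+\alpha_{134}-\alpha_{234}=0.
\]

The denominator of $\alpha_{123}$ is a product of linear forms over
$\overline{\F}_p$. A pole other than $x_{12}$, $x_{13}$, $x_{23}$ would occur
in only one term of the last equation. A pole of order $k\geq1$ along
$x_{12}$ has leading coefficient $\lambda x_{23}^{k+1}$ with $\lambda\neq0$,
and this is not cancelled by the coefficient $\lambda x_{24}^{k+1}$ from
$\alpha_{124}$. So $\alpha$ is linear. An alternating linear form in three
variables is zero, as $p$ is odd. Thus $\Xi$ has no poles, and so it is zero.
\end{proof}

\subsection{Four lines in a plane}

Let $[\lambda]\in\Z_p$ denote the Teichm\"uller representative of the residue
class of $\lambda\in\Z_p$. For a unit $\lambda$ write
$\lambda=[\lambda](1+p\,\eta(\lambda))$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
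Let $\lambda\in\Z_p$ with $\lambda\not\equiv0,1\bmod p$, and consider the
forms
\[
u_1=b,\qquad u_2=a,\qquad u_3=a+\lambda b,\qquad u_4=a+b.
\]
Put $d_{ij}=\det(u_i,u_j)$ and $\eta_{ij}=\eta_{ji}=\eta(d_{ij})$. Then
$\eta_{23}=\eta(\lambda)$, $\eta_{34}=\eta(1-\lambda)$, and the remaining
$\eta_{ij}$ are zero. Let $\vartheta_{ij}$ be the derivation that fixes $u_i$
and kills $u_j$.

Let $f\in C_2$ be integral and put $f_{ij}=d_{ij}f(u_i,u_j)=-f_{ji}$. The
exponents of $f$ are $-1$ modulo $q$, so for any unit $\mu$,
\[
\mu f(\mu u_i,u_j)\equiv
\bigl(1+p\,\eta(\mu)(1+\vartheta_{ij})\bigr)f(u_i,u_j)\pmod{p^2}.
\]
Put $Q_{ijk}=d_{ij}d_{jk}d_{ki}\,(Rf)(d_{jk}u_i,d_{ki}u_j)$. Since
$d_{jk}u_i+d_{ki}u_j+d_{ij}u_k=0$, we obtain
\[
Q_{ijk}\equiv\sum_{\text{cyclic}}
\bigl(1+p\,\eta_{jk}(1+\vartheta_{ij})+p\,\eta_{ki}(1+\vartheta_{ji})\bigr)
f_{ij}\pmod{p^2}.
\]
In $Q_{123}-Q_{124}+Q_{134}-Q_{234}$ the terms without a factor $p$ cancel.
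After dividing by $p$, we have two operators of finite order that agree on
$\bar C_2=S_2$. The one on the left has symbol zero by~\eqref{eqn:rho} and
Proposition~\ref{prop:zero}. By Lemma~\ref{lem:symbol}, so does the one on
the right. The functions $d_{1j}/(u_1u_j)$ all have the same residue along
$u_1$, and therefore
\[
\eta(\lambda)\vartheta_{12}
+\bigl(\eta(1-\lambda)-\eta(\lambda)\bigr)\vartheta_{13}
-\eta(1-\lambda)\vartheta_{14}\equiv0\pmod p.
\]
The three derivations send $a$ to $0$, $-\lambda b$ and $-b$. Hence
\begin{equation}\label{eqn:log}
\lambda\eta(\lambda)+(1-\lambda)\eta(1-\lambda)\equiv0\pmod p.
\end{equation}
As $p\lambda\eta(\lambda)\equiv\lambda-[\lambda]\bmod p^2$, this says that
\[
[\lambda]+[1-\lambda]\equiv1\pmod{p^2}.
\]
The last congruence also holds for $\lambda=0,1$. Summing it over
$\lambda=0,\ldots,p-1$ gives $0\equiv p\bmod p^2$. So there is no
$\BP$-ideal, and by Proposition~\ref{prop:ideal} the spectrum $\BP$ is not a
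Thom spectrum.
\end{proof}

\begin{rem}
Up to sign, the left-hand side of~\eqref{eqn:log} is
$(\lambda^p+(1-\lambda)^p-1)/p$, the finite logarithm studied by
Kontsevich~\cite{Ko}.
\end{rem}

\begin{rem}
For $p=2$, Proposition~\ref{prop:generators} controls only one parity class of
generators. We cannot exclude relations with linear terms in the other class,
and the arguments of this part need relations without linear terms. We do not
know whether $\BP$ is a Thom spectrum at the prime $2$.
\end{rem}

\end{document}
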